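\documentclass[prd,twocolumn,amsmath,amssymb]{revtex4}
\usepackage{bm}
\newcommand{\Tr}{{\rm Tr}\,}

\begin{document}

\title{Spontaneous symmetry breaking in three-dimensional
antiferromagnetic RP$^{N-1}$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the antiferromagnetic RP$^{N-1}$ model on the cubic lattice.
Its finite-temperature transition, and the staggered gauge-invariant
order parameter used in its Landau-Ginzburg-Wilson (LGW) description,
have so far been inferred from simulations with $N\le4$. We prove that
for $N=3$, 4, and 5 the model has a transition at finite temperature,
with a low-temperature phase that breaks both the O($N$) symmetry and
the symmetry between the two sublattices. The staggered order saturates
as the temperature vanishes, while it does not for any $N\ge7$. The main
tool is an infrared bound that requires no Gaussian domination and
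applies to every continuous symmetric nearest-neighbor interaction
between compact spins. We do not determine the order of the transition.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The Landau-Ginzburg-Wilson (LGW) description of a phase transition takes
as its input an order parameter and the symmetries that it breaks. In
unfrustrated ferromagnets these can be read off from the ground states.
The situation is different when the ground states are extensively
degenerate. In that case order can only be produced by entropy, and even
the existence of a transition is not obvious.

An example is the three-dimensional (3D) antiferromagnetic RP$^{N-1}$
(ARP$^{N-1}$) model, whose spins are directors that prefer to be
orthogonal to their neighbors. For $N=3$, simulations find a continuous
transition in the O(5) universality class~\cite{BFMM-97,FMSTV-05}.
Pelissetto, Tripodo, and Vicari~\cite{PTV-18} considered $N=4$. Assuming
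a staggered gauge-invariant order parameter, they found no stable fixed
point in the LGW theory. Their Monte Carlo data indicate instead a
continuous transition at $\beta_c=6.779(2)$. The complex version of the
model shows the same conflict~\cite{DPV-15,PTV-17}. Reehorst, Refinetti,
and Vichi~\cite{RRV-20} later isolated a conformal-bootstrap region
compatible with the numerical exponents. They also pointed out that,
beyond ARP$^2$, no proof is known that the ordered phase breaks the
sublattice symmetry. To our knowledge, the existence of an ordered phase
at positive temperature has not been proved for any $N\ge3$.

The usual proof of continuous symmetry breaking rests on the infrared
bound of Fr\"ohlich, Simon, and Spencer~\cite{FSS-76,FILS-78,Biskup-09}.
It covers the ferromagnetic RP$^{N-1}$ model~\cite{AZ-82}. It needs
reflection positivity in planes that bisect the bonds, which the
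antiferromagnet lacks for $N\ge3$. Recent alternatives concern other
special classes, such as disordered models on the Nishimori
line~\cite{GS-21} and Villain-type interactions~\cite{Han-26}.

In this paper we prove that the ARP$^{N-1}$ model has a
finite-temperature transition and staggered long-range order for
$N=3,4,5$. For $N=4$ this turns the numerical evidence for a transition,
and the assumption made in Ref.~\cite{PTV-18} on the ordered phase, into
a theorem. For $N=5$ it establishes a transition that was not
investigated there. The proof is based on an infrared bound for
arbitrary nearest-neighbor interactions, which uses only reflections in
coordinate and diagonal planes passing through the sites. The question
whether the $N=4$ transition is continuous is not settled by our
results.

Coordinate and diagonal reflections have been combined before. Aizenman
and Duminil-Copin~\cite{ADC-21} used the corresponding spectral
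representations, together with the standard infrared bound, to control
the two-point function of Ising and $\phi^4$ models. Qiu~\cite{Qiu-26}
used them to prove rotational invariance in ferromagnets, for which he
also constructed states with both positivity properties, in part by
means of auxiliary couplings. What we add is that these reflections by
themselves imply an infrared bound, and that suitable states exist for
every nearest-neighbor interaction.

The paper is organized as follows. In Sec.~\ref{model} we define the
models and state the results. In Sec.~\ref{irb} we derive the infrared
bound. In Sec.~\ref{lowt} we determine the local structure of the
ARP$^{N-1}$ states at low temperature. In Sec.~\ref{order} we prove
long-range order for $N=3,4,5$ and discuss larger $N$.
Sec.~\ref{conclu} contains our conclusions. The reflection-positive
states are constructed in the appendix.

\section{Equilibrium states of the ARP$^{N-1}$ models}
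\label{model}

The ARP$^{N-1}$ model has unit vectors $s_x\in\mathbb R^N$ on the sites
of $\mathbb Z^3$ and Boltzmann weight $e^{-\beta H}$, with
\begin{equation}
H=\sum_{\langle xy\rangle}(s_x\cdot s_y)^2 .
\label{ham}
\end{equation}
It is invariant under global O($N$) transformations and under the local
changes $s_x\to-s_x$. We also consider general \emph{nearest-neighbor
models}. In these the spins take values in a compact metric space with
an a priori probability measure, and each bond has weight
$e^{-h(s_x,s_y)}$. The function $h$ is continuous, symmetric, and the
same on all bonds.

We use the following standard facts~\cite{Georgii}. Let
$S(X)=-\langle\ln\rho_X\rangle\le0$ be the entropy of a finite set $X$
of spins, where $\rho_X$ is their density with respect to the a priori
measure. On translation-invariant probability measures $\mu$, the
entropy per site $\bar S(\mu)$ is affine and upper semicontinuous. The
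maximizers of
\begin{equation}
f(\mu)=\bar S(\mu)-\sum_{i=1}^3\langle h(s_0,s_{e_i})\rangle
\label{varp}
\end{equation}
are exactly the translation-invariant Gibbs states. We call them
\emph{equilibrium states}. They form a nonempty compact convex set.

Given a continuous single-site observable
$\phi_x=\phi(s_x)\in\mathbb R^k$, we write
\begin{equation}
G(x)=\langle\phi_0\cdot\phi_x\rangle=\int e^{ip\cdot x}\,\Gamma(dp),
\end{equation}
where $\Gamma$ is a positive measure on the Brillouin zone. Let
$\mathcal R$ be the set of the 18 vectors $\pm2e_i$ and
$\pm e_i\pm e_j$ ($i\ne j$), and define
\begin{align}
w(p)&=\max_{t\in\mathcal R}\,[1-\cos(p\cdot t)],\\
\varepsilon&=\max_{t\in\mathcal R}\,[G(0)-G(t)] .
\end{align}
The function $w$ vanishes only at $p=0$ and $p=\bm\pi=(\pi,\pi,\pi)$,
and it does so quadratically. Hence $1/w$ is integrable.

\medskip\noindent\textbf{Theorem 1.}
\textit{For every nearest-neighbor model and every $\phi$ there is an
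equilibrium state in which}
\begin{align}
\Gamma(dp)&=m_0\,\delta_0+m_\pi\,\delta_{\bm\pi}
 +\widetilde G(p)\,\frac{d^3p}{(2\pi)^3},\nonumber\\
0&\le\widetilde G(p)\le\frac{128\,\varepsilon}{w(p)} .
\label{bound}
\end{align}

In the ARP$^{N-1}$ model we take
$\phi_x=P_x=s_xs_x^T-\mathbb I/N$, so that
$G(x)=\langle(s_0\cdot s_x)^2\rangle-1/N$ and $\varepsilon\le1$. Let
$Q_{\rm e}$ and $Q_{\rm o}$ be the spatial averages of $s_xs_x^T$ over
the even and the odd sites. They exist almost surely by the ergodic
theorem. The order parameter of Ref.~\cite{PTV-18}, normalized per site,
is
\begin{equation}
M=\lim_{\Lambda\uparrow\mathbb Z^3}\frac1{|\Lambda|}
\sum_{x\in\Lambda}(-1)^{x_1+x_2+x_3}P_x=\frac{Q_{\rm e}-Q_{\rm o}}2 .
\end{equation}
The atoms of $\Gamma$ at $\bm\pi$ and $0$ are the mean squares of the
staggered and uniform averages of $P_x$. Therefore
\begin{equation}
m_\pi=\langle\Tr M^2\rangle,\quad
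m_\pi-m_0=\frac1N-\langle\Tr Q_{\rm e}Q_{\rm o}\rangle .
\label{atoms}
\end{equation}
The trace norm satisfies $\Tr|M|\le1$, with equality exactly when
$Q_{\rm e}Q_{\rm o}=0$.

\medskip\noindent\textbf{Theorem 2.}
\textit{Let $N=3$, $4$, or $5$. In the equilibrium states of Theorem 1,}
\begin{equation}
\lim_{\beta\to\infty}\langle\Tr|M|\rangle=1,\quad
\liminf_{\beta\to\infty}\,\langle\Tr M^2\rangle\ge\frac1N .
\label{lro}
\end{equation}
\textit{For all sufficiently large $\beta$ there are extremal Gibbs
states with $M\ne0$. They are invariant neither under {\rm O($N$)} nor
under translations by one site. In particular, the model has a phase
transition at finite $\beta$.}

\medskip\noindent\textbf{Theorem 3.}
\textit{Let $N\ge7$. There is a sequence $\beta_j\to\infty$ along which
$\Tr|M|\le6/N+o(1)$ almost surely in every equilibrium state.}

\section{Infrared bound for nearest-neighbor models}
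\label{irb}

\subsection{Reflection-positive states}

Let $\alpha$ be one of the vectors $e_i$ or $e_i\pm e_j$, and set
\begin{equation}
n(x)=\alpha\cdot x,\quad t=\frac{2\alpha}{|\alpha|^2},\quad
\theta x=x-n(x)\,t .
\label{mirror}
\end{equation}
Then $\theta$ is the reflection in the lattice plane $n=0$. Up to sign,
the nine vectors $t$ exhaust $\mathcal R$. The height $n$ changes by at
most one along a bond.

\medskip\noindent\textbf{Proposition 1.}
\textit{For every nearest-neighbor model and every $\phi$ there is an
equilibrium state such that, for all nine reflections, the matrix
$G(y-\theta x)$, indexed by the sites with $n(x),n(y)\ge0$, is symmetric
and positive semidefinite.}
\medskip

For each reflection separately such a state can be obtained from a
suitable torus. However, the usual cubic tori are not cut into two
halves by the diagonal mirrors, and the limiting state may depend on the
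choice of torus. The proof of the proposition, given in
App.~\ref{app}, selects the state by a variational condition instead. In
the rest of this section we work in that state.

\subsection{Bound for a single reflection}

Define the positive measures
\begin{equation}
\Gamma_t(dp)=[1-\cos(p\cdot t)]\,\Gamma(dp),\qquad t\in\mathcal R .
\end{equation}
Their total mass is at most $\varepsilon$. Let $\mathsf A_t$ denote the
average of a measure over the shifts $p\to p+ut$, $0\le u\le2\pi$. This
operation preserves positivity and removes the Fourier coefficients with
$t\cdot x\ne0$. We claim that
\begin{equation}
\Gamma_t\le2\,\mathsf A_t\Gamma_t .
\label{one}
\end{equation}

The half-lattice $n(x)\ge0$ is an abelian semigroup with involution
$x^*=-\theta x$. By Proposition 1, $G$ is a bounded positive-definite
function on it. The theorem of Lindahl and Maserick~\cite{LM-71} states
that any such function is an integral, with respect to a positive
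measure, of bounded multiplicative functions $\chi$ obeying
$\chi(x^*)=\overline{\chi(x)}$. Extended to $\mathbb Z^3$ by
$\chi(-x)=\overline{\chi(x)}$, these functions are
\begin{equation}
\chi(x)=\lambda^{|n(x)|}e^{iq\cdot x},\quad0\le\lambda\le1,\quad
e^{iq\cdot t}=1,
\end{equation}
with $0^0=1$. The last condition follows from $x+x^*=n(x)t$ when
$\lambda>0$. For $\lambda=0$ we may take $q\perp t$.

Since Eq.~(\ref{one}) is linear in $\Gamma$, it suffices to check it for
$G=\chi$. If $\lambda=1$, then $\Gamma_t=0$. If $\lambda<1$, then
$\Gamma$ is carried by the circle $p=q+u\alpha$, where its density with
respect to $du/2\pi$ is the Poisson kernel. On this circle
$p\cdot t=2u$ modulo $2\pi$, so the density of $\Gamma_t$ is
\begin{equation}
\frac{2(1-\lambda^2)\sin^2u}{(\lambda-\cos u)^2+\sin^2u}
\le2(1-\lambda^2).
\end{equation}
The average of this density is $\chi(0)-\chi(t)=1-\lambda^2$. This
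proves Eq.~(\ref{one}).

\subsection{Combination of the reflections}

If $t=t'+t''$ with all three vectors in $\mathcal R$, the inequality
$|\sin(u+v)|\le|\sin u|+|\sin v|$ gives
\begin{equation}
\Gamma_t\le2\,(\Gamma_{t'}+\Gamma_{t''}).
\label{split}
\end{equation}
Every $t\in\mathcal R$ lies in a coordinate plane, say $x_3=0$. It is
the sum of two elements of $\mathcal R$ in that plane, neither of which
is parallel to $t$:
\begin{align}
2e_1&=(e_1+e_2)+(e_1-e_2),\nonumber\\
e_1+e_2&=2e_1+(e_2-e_1).
\label{inpl}
\end{align}
Every element of $\mathcal R$ in that plane is also the sum of two
elements outside it:
\begin{align}
2e_1&=(e_1+e_3)+(e_1-e_3),\nonumber\\
e_1+e_2&=(e_1+e_3)+(e_2-e_3).
\label{outpl}
\end{align}
The other cases follow by cubic symmetry.

We apply Eq.~(\ref{one}) three times. Between the applications we use
Eq.~(\ref{split}), first with the decomposition (\ref{inpl}) and then
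with (\ref{outpl}). The result is
\begin{equation}
\Gamma_t\le32\sum\mathsf A_t\mathsf A_{t_1}\mathsf A_{t_2}\Gamma_{t_2},
\end{equation}
where the sum has four terms, and $t,t_1,t_2$ are linearly independent
in each of them. The three averages remove all Fourier coefficients with
$x\neq0$. Each term is thus a uniform measure of mass at most
$\varepsilon$, and
\begin{equation}
\Gamma_t(dp)\le128\,\varepsilon\,\frac{d^3p}{(2\pi)^3}
\qquad\text{for all }t\in\mathcal R .
\end{equation}
Choosing at each $p\ne0,\bm\pi$ the vector $t$ that realizes $w(p)$, we
obtain Theorem 1.

\section{Low-temperature behavior of the ARP$^{N-1}$ models for $N\le5$}
\label{lowt}

In a ground state only neighboring spins have to be orthogonal. We now
show that, for $N\le5$, entropy selects much more rigid configurations.

\medskip\noindent\textbf{Proposition 2.}
\textit{Let $N=3$, $4$, or $5$, and let $x,y$ be any two sites of
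opposite parity. Then $\langle(s_x\cdot s_y)^2\rangle\to0$ as
$\beta\to\infty$, uniformly over the equilibrium states.}
\medskip

The proof makes rigorous a counting of soft modes, of the kind used to
predict order by disorder~\cite{MC-98}. We set $\delta=\beta^{-1/2}$ and
$\tau=\ln(1/\delta)$. The constants $C$ depend only on $N$.

\subsection{Lower bound on the free-energy functional}

Consider the product measure in which the even spins are uniform within
distance $\delta$ of a fixed unit vector $v$, and the odd spins are
uniform in the band $|s\cdot v|\le\delta$. These sets have volumes of
order $\delta^{N-1}$ and $\delta$, and $|s_x\cdot s_y|\le2\delta$ on
every bond. Averaging over the two choices of sublattice, we find that
every equilibrium state satisfies
\begin{equation}
f(\mu)\ge-\frac N2\,\tau-C .
\label{flow}
\end{equation}
Since $\bar S\le0$, it follows that on every bond
\begin{equation}
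\langle(s_x\cdot s_y)^2\rangle\le C\delta^2(\tau+1).
\label{bond}
\end{equation}

\subsection{Local exponents}

The six neighbors of a site $z$ form an octahedron $O_z$. We call the
faces of these octahedra \emph{triangles} and their sides \emph{edges}.
Edges join next-nearest neighbors. The octahedra $O_z$ and
$O_{z\pm e_i\pm e_j}$ share an edge. Hence any two triangles on the same
sublattice are joined by a chain of triangles in which consecutive ones
share an edge.

For $u\ge0$, let $[u]$ be $\ln u/\ln\delta$ truncated to the interval
$[0,1]$, with $[0]=1$. For a triangle $T$, let
$\sigma_1\ge\sigma_2\ge\sigma_3$ be the singular values of the
$N\times3$ matrix formed by its spins. For $x\in T$, let $d(T,x)$ be the
distance of $s_x$ from the span of the other two spins. We define
\begin{align}
a(xy)&=[\,|s_x\wedge s_y|\,]&&\text{for an edge }xy,\nonumber\\
a(T)&=\min_{xy\subset T}a(xy),\quad& b(T)&=[\sigma_3],\nonumber\\
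c(T,x)&=[d(T,x)],\quad& g(xy)&=[\,|s_x\cdot s_y|\,].
\end{align}

Take any sequence of equilibrium states with $\beta\to\infty$. By
compactness, we may pass to a subsequence along which the joint law of
all these variables converges. The limiting law is translation
invariant, and we denote its expectation by $\mathbb E$. Multiplying $u$
by a bounded factor changes $[u]$ by $O(1/\tau)$, so such factors
disappear in the limit.

We need a few relations that hold almost surely in the limit. First,
$1\le\sigma_1^2\le3$ and
\begin{equation}
\sum_{i<j}\sigma_i^2\sigma_j^2=\sum_{xy\subset T}|s_x\wedge s_y|^2 ,
\end{equation}
so that $[\sigma_2]=a(T)$. Next, for $T=\{x,u,v\}$,
\begin{equation}
b(T)+a(T)-a(uv)\le c(T,x)\le b(T).
\label{cb}
\end{equation}
The upper bound follows from $\sigma_3\le d(T,x)$. If $a(uv)<1$, the
lower bound follows from
$d(T,x)|s_u\wedge s_v|=\sigma_1\sigma_2\sigma_3$. If $a(uv)=1$, it
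follows from $d(T,x)\le|s_x\wedge s_u|$.

Finally, Eq.~(\ref{bond}) gives $g=1$ on every bond, and for any site
$y$ we have
\begin{align}
g(xy)&\ge\min\{g(uy),a(xu)\},\label{g1}\\
g(xy)&\ge\min\{g(uy),g(vy),c(T,x)\}-a(uv).\label{g2}
\end{align}
To obtain Eq.~(\ref{g1}) we project $s_x$ on $s_u$. To obtain
Eq.~(\ref{g2}) we project it on the span of $s_u$ and $s_v$, and note
that both coefficients are bounded by $1/|s_u\wedge s_v|$.

\subsection{Upper bound on the free-energy functional}

Fix one of the 48 lexicographic orders of $\mathbb Z^3$ obtained by
permuting and reversing the axes. The three neighbors that precede $x$
form a face $T_x$ of $O_x$. Every face occurs for some order. Let
$a_x^*$ be the largest $a(xy)$ among the edges whose last site is $x$.
Let $c_x^*$ be the largest $c(T,x)$ among the triangles whose last site
is $x$. We denote by $X$ the finite set of earlier spins that appear in
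$T_x$ and in these definitions. The chain rule, and the fact that
conditioning lowers the entropy, give $\bar S\le S(s_x|X)$.

Let the label $\kappa$ record an edge that realizes $a_x^*$, a triangle
that realizes $c_x^*$, and the values $\tilde a,\tilde c$ of
$a_x^*,c_x^*$ rounded down to multiples of $1/\tau$. It takes
$O(\tau^2)$ values, hence
\begin{equation}
\bar S\le S(s_x|X,\kappa)+O(\ln\tau).
\end{equation}
Let $\Pi_1$ project on the orthogonal complement of the earlier spin of
that edge. Let $\Pi_2$ project on the orthogonal complement of the two
earlier spins of that triangle. The matrix
\begin{equation}
B=\beta\sum_{y\in T_x}s_ys_y^T+\delta^{-2\tilde a}\,\Pi_1
+\delta^{-2\tilde c}\,\Pi_2
\end{equation}
is a function of $(X,\kappa)$. Its last two terms contribute at most 2
to $s_x^TBs_x$, while the first one has the energy per site as its mean
contribution. The Gibbs inequality for the conditional law of $s_x$ now
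gives
\begin{align}
f(\mu)&\le\Big\langle\ln\int ds\,e^{-s^TBs}\Big\rangle+O(\ln\tau)
\nonumber\\
&\le-\tfrac12\langle\ln\det(\mathbb I+B)\rangle+O(\ln\tau).
\label{fup}
\end{align}
The second line follows by restricting the Gaussian integral of
$e^{-u^T(\mathbb I+B)u}$ over $\mathbb R^N$ to the unit ball.

Write the eigenvalues of $\mathbb I+B$, in decreasing order, as
$\delta^{-2k_j}$. The $j$th eigenvalue of a sum of positive matrices is
at least the $j$th eigenvalue of each term. Thus, up to $O(1/\tau)$,
\begin{gather}
k_1\ge1,\quad k_2\ge1-a(T_x),\quad k_3\ge1-b(T_x),\nonumber\\
k_{N-2}\ge c_x^*,\quad k_{N-1}\ge a_x^*,\quad k_N\ge0 .
\end{gather}
Equations (\ref{flow}) and (\ref{fup}) require
$\langle\sum_jk_j\rangle\le N/2+o(1)$. With
$\Delta=\mathbb E[a_x^*-a(T_x)]$, we obtain in the limit
\begin{align}
\mathbb E\max\{1-a(T_x),a_x^*\}&\le\tfrac12&&(N=3),\label{n3}\\
\mathbb E\max\{1-b(T_x),a_x^*\}&\le\mathbb E\,a(T_x)&&(N=4),\label{n4}\\
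\Delta+\mathbb E\max\{1-b(T_x),c_x^*\}&\le\tfrac12&&(N=5).\label{n5}
\end{align}

\subsection{Orthogonality of the two sublattices}

Every edge and every triangle has a translate whose last site is $x$.
Therefore, for each edge $uv$ of $T_x$,
\begin{equation}
0\le\mathbb E[a(uv)-a(T_x)]\le\Delta .
\label{delta}
\end{equation}
Together with Eq.~(\ref{cb}), this gives
$\mathbb E\,c_x^*\ge\mathbb E\,b(T_x)-\Delta$.

In Eqs.~(\ref{n3}) and (\ref{n5}) we bound the maximum from below by the
mean of its two arguments. In Eq.~(\ref{n4}) we bound it by $a_x^*$. In
all three cases we find $\Delta\le0$. Hence $\Delta=0$ and these bounds
are saturated. Almost surely,
\begin{align}
a_x^*&=1-a(T_x)&&(N=3),\label{e3}\\
a_x^*&\ge1-b(T_x)&&(N=4),\label{e4}\\
c_x^*&=1-b(T_x)&&(N=5),\label{e5}
\end{align}
and, for $N=5$, $\mathbb E\,c_x^*=\mathbb E\,b(T_x)$.

These conclusions hold for every order. By Eq.~(\ref{delta}), the three
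edges of any triangle have the same exponent. Thus $a$ takes a single,
possibly random, value on each sublattice, say $a_{\rm e}$ and
$a_{\rm o}$. Moreover, $c(T,x)=b(T)$ by Eq.~(\ref{cb}).

Suppose first that $a_{\rm e}>0$. Given an odd site $y$ and an even site
$x$, we iterate Eq.~(\ref{g1}) along a path of edges from a neighbor of
$y$ to $x$. This gives $g(xy)\ge a_{\rm e}>0$. The case $a_{\rm o}>0$ is
the same. For $N=3$ there is no other case, because
$a_{\rm e}+a_{\rm o}=1$.

It remains to consider the event $a_{\rm e}=a_{\rm o}=0$. We show that
on this event there is a sublattice on which all triangles have
$b\ge1/2$. For $N=4$, Eq.~(\ref{e4}) gives $b=1$ on all triangles.

For $N=5$, every triangle satisfies
$\mathbb E\,b(T)\le\mathbb E\,c_x^*=\mathbb E\,b(T_x)$. Since $T_x$ can
be any face of $O_x$, all these expectations are equal. Hence
$b(T)=c_x^*$ almost surely for every triangle whose last site is $x$.
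Each vertex of $O_z$ is the last one for some order, so the four faces
that meet there have the same $b$. It follows that $b$ takes a single
value $b_z$ on $O_z$. Now let $e$ be the unit vector along the least
significant axis of the order, pointing toward later sites. Then $x$ is
the last site of a face of $O_{x+e}$, and Eq.~(\ref{e5}) becomes
$b_{x+e}=1-b_x$. As $e$ can be any of the six unit vectors, $b_z\ge1/2$
for all $z$ of one parity, as claimed.

Let $x$ belong to the sublattice on which $b\ge1/2$, and let $y$ belong
to the other one. The vertices $u$ of a face of $O_y$ have $g(uy)=1$.
Iterating Eq.~(\ref{g2}) along a chain of triangles from this face to
$x$, we obtain $g(xy)\ge1/2$.

In all cases $g(xy)>0$ almost surely for sites of opposite parity. This
implies that $s_x\cdot s_y\to0$ in probability along the subsequence.
Since the original sequence of states was arbitrary, Proposition 2
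follows.

\section{Staggered order in the ARP$^{N-1}$ lattice models}
\label{order}

\subsection{The cases $N=3,4,5$}

Proposition 2 concerns fixed distances. The infrared bound allows us to
exchange the limits of low temperature and large distance. Let
$\Lambda_R$ be the set of odd sites in $[-R,R]^3$, and let $F_R(p)$ be
the average of $e^{ip\cdot x}$ over $\Lambda_R$. Then $|F_R|\le1$,
$F_R(0)=1$, and $F_R(\bm\pi)=-1$. For all other $p$, $F_R(p)\to0$ as
$R\to\infty$. In the states of Theorem 1, Eqs.~(\ref{bound}) and
(\ref{atoms}) give
\begin{align}
\langle\Tr Q_{\rm e}Q_{\rm o}\rangle\le{}&
\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}\langle(s_0\cdot s_x)^2\rangle
\nonumber\\
&+128\int\frac{d^3p}{(2\pi)^3}\,\frac{|F_R(p)|}{w(p)} .
\label{crit}
\end{align}
The last term does not depend on $\beta$, and it vanishes as
$R\to\infty$ by dominated convergence. At fixed $R$, the first term
vanishes as $\beta\to\infty$ by Proposition 2. Therefore
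$\langle\Tr Q_{\rm e}Q_{\rm o}\rangle\to0$. The first statement in
Eq.~(\ref{lro}) follows because $\Tr|M|$ is a continuous function on the
compact set of pairs $(Q_{\rm e},Q_{\rm o})$. The second one follows
from Eq.~(\ref{atoms}) and $m_0\ge0$.

The matrix $M$ is unchanged when finitely many spins are modified, so it
is constant in each extremal Gibbs state. If $m_\pi>0$, the
decomposition of our state contains extremal states with $M\ne0$. A
nonzero traceless matrix is not O($N$) invariant, and $M$ changes sign
under a translation by one site. On the other hand, for small $\beta$
the Gibbs state is unique by Dobrushin's criterion~\cite{Georgii}, so
that $M=0$. This completes the proof of Theorem 2.

The same argument applies to the antiferromagnetic CP$^{N-1}$ models of
Refs.~\cite{DPV-15,PTV-17}. For complex spins the volumes leading to
Eq.~(\ref{flow}) are squared, and so is the Gaussian integral in
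Eq.~(\ref{fup}). Equations (\ref{n3})--(\ref{n5}) and the geometric
relations are unchanged. Theorem 2 therefore also holds for these
models, with U($N$) in place of O($N$).

\subsection{The case $N\ge7$}

Consider a Gibbs state that is invariant and ergodic under even
translations. We integrate by parts in $s_x$ along the vector field
$Us-(s\cdot Us)s$, where $U$ is a symmetric matrix. Its divergence on
the sphere is $\Tr U-N\,s\cdot Us$. We obtain
\begin{equation}
\Tr U-\Tr UW_x=2\beta\sum_{y\sim x}
\langle(s_x\cdot s_y)(s_y\cdot Us_x)\rangle,
\end{equation}
where the sum runs over the neighbors of $x$, and
\begin{equation}
W_x=\langle(N-\mathcal E_x)s_xs_x^T\rangle,\quad
\mathcal E_x=2\beta\sum_{y\sim x}(s_x\cdot s_y)^2 .
\end{equation}
Each term on the right-hand side is symmetric in $x$ and $y$. The sum is
thus the same on the two sublattices, and $W_x=W$ does not depend on
$x$.

Since $\mathcal E_x\ge0$, we have both $W\le NQ_{\rm e}$ and
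$W\le NQ_{\rm o}$. If $\Pi$ is the projector on the positive eigenspace
of $M$, then
\begin{align}
N-\langle\mathcal E_x\rangle=\Tr W
&\le N\,\Tr[\Pi Q_{\rm o}+(\mathbb I-\Pi)Q_{\rm e}]\nonumber\\
&=N(1-\Tr|M|).
\end{align}
Hence $\Tr|M|\le\langle\mathcal E_x\rangle/N$.

Let $F(\beta)=\max_\mu f(\mu)$, which is a convex function. Wherever it
is differentiable, $\langle\mathcal E_x\rangle=-4\beta F'(\beta)$ in all
the states considered here. In a finite box, we integrate the spins one
at a time in reverse lexicographic order. Each spin interacts with at
most three earlier ones, so each integration gives at least a constant
times $\delta^3$. Thus $F\ge-\frac32\ln\beta-C$ for $\beta\ge1$. It
follows that $-4\beta F'\le6+o(1)$ along some sequence
$\beta_j\to\infty$. Decomposing an equilibrium state into ergodic
components, we obtain Theorem 3.

\section{Conclusions}
\label{conclu}

We have proved that the 3D ARP$^{N-1}$ models with $N=3,4,5$ have a
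finite-temperature transition. At low temperature the staggered
gauge-invariant matrix $M$ is nonzero, and both the O($N$) symmetry and
the sublattice symmetry are broken. As $\beta\to\infty$, the two
sublattices occupy orthogonal subspaces of $\mathbb R^N$. Such a
saturation does not occur for $N\ge7$. For the ARP$^3$ model, the
existence of a transition and the identification of the low-temperature
order parameter, which underlie the analyses of
Refs.~\cite{PTV-18,RRV-20}, no longer depend on simulations or
assumptions.

The infrared bound (\ref{bound}) is not specific to these models. For
instance, consider unit vectors with $h=\beta V(s_x\cdot s_y)$, where
$V$ is any continuous function with a unique minimum at 1, and take
$\phi_x=s_x$. As $\beta\to\infty$, the energy tends to its minimum, so
that $G(e_1)\to1$ and $\varepsilon\to0$. Equation (\ref{bound}) then
gives $m_0\to1$. Thus all these O($N$) ferromagnets order in three
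dimensions, whether or not they are reflection positive through bonds.

Several questions are left open. We have not determined the order of the
ARP$^3$ transition, so its conflict with the LGW prediction remains
unresolved. We have not excluded intermediate phases or identified the
unbroken subgroup. Our threshold in $\beta$ is not explicit, and
long-range order is proved for the selected states rather than for all
equilibrium states. Finally, the case $N=6$ is undecided, and Theorem 3
does not exclude partial order for $N\ge7$.

\appendix

\section{Construction of the reflection-positive states}
\label{app}

In this appendix we prove Proposition 1. We normalize $\phi$ so that
$|\phi|\le1$. Among the equilibrium states, we choose a state $\mu$ that
maximizes the continuous functional
\begin{equation}
\Phi(\mu)=\frac12\sum_{x\ne0}J(x)G(x),\qquad J(x)=|x|^{-6}.
\end{equation}
This choice does not refer to any particular mirror. We fix one of the
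reflections (\ref{mirror}) and show that a failure of positivity would
allow us to increase $\Phi$ by gluing together reflected slabs of $\mu$.

\subsection{Gluing of slabs}

Consider the prism of sites whose orthogonal projection on the plane
$n=0$ lies in a half-open parallelogram made of $K\times K$ unit cells
of the lattice in that plane. The prism is invariant under translations
by $t$ and under reflections in all planes $n=j$. Each such plane
contains $A=K^2$ of its sites, whose spins we denote by $X_j$. Unless
otherwise stated, limits refer to $K\to\infty$.

By subadditivity, the limit
\begin{equation}
S_r=\lim A^{-1}S(X_j,\dots,X_{j+r-1})
\end{equation}
exists, and $S_r/r\to\bar S(\mu)$ as $r\to\infty$. It does not depend on
$j$, since adding or removing $O(K)$ sites changes the entropy of a
Gibbs state by $O(K)$. By strong subadditivity, $S_{r+1}-S_r$ is
nonincreasing, and hence it decreases to $\bar S(\mu)$.

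Fix a thickness $\ell$. Let $Y_0$ and $Y_\ell$ be discrete random
variables, jointly distributed with the spins, whose Shannon entropies
are $o(A)$. Set $Z=(Y_0,X_0,\dots,X_\ell,Y_\ell)$. We form a Markov
chain of $K$ copies of $Z$, with $K$ even. The second copy shares
$(X_\ell,Y_\ell)$ with the first and is conditionally independent of it.
The third shares $(X_0,Y_0)$ with the second, and so on. We place the
copies on consecutive slabs of the prism, reflecting each time in the
shared plane, which we call a \emph{wall}. We then drop the last plane,
tile $\mathbb Z^3$ with independent copies of the resulting block, and
average over translations. Let $\nu$ be a limit point of these measures.

Every bond of the prism lies within a slab, and each slab is an
isometric copy of a slab of $\mu$. Thus $\nu$ and $\mu$ have the same
energy per site. Conditioning on a variable $Y$ lowers the entropy by at
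most the Shannon entropy of $Y$. Each new slab therefore adds an entropy
of at least $A(S_{\ell+1}-S_1)-o(A)$. By upper semicontinuity,
\begin{equation}
\bar S(\nu)\ge\frac{S_{\ell+1}-S_1}{\ell}\ge\bar S(\mu).
\label{glue}
\end{equation}
Since $\mu$ maximizes $f$, both inequalities are equalities and $\nu$ is
an equilibrium state. In particular,
\begin{equation}
\Phi(\nu)\le\Phi(\mu).
\label{max}
\end{equation}

Taking constant variables $Y$, we learn that
$S_r=S_1+(r-1)\bar S(\mu)$ for all $r\ge1$. Let $I$ be the mutual
information between $(X_{-\ell},\dots,X_{-1})$ and $(X_1,\dots,X_\ell)$,
conditioned on $X_0$. Then
\begin{equation}
\lim I/A=2S_{\ell+1}-S_1-S_{2\ell+1}=0 .
\label{mi}
\end{equation}

\subsection{Removal of the conditional correlations}

We now construct a variable $Y$ of entropy $o(A)$ such that, for every
fixed displacement $z$,
\begin{equation}
\sum_x\big\langle|{\rm Cov}(\phi_x,\phi_{x+z}|X_0,Y)|\big\rangle=o(A).
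\label{pin}
\end{equation}
Here the covariance is summed over the components. The sum runs over the
pairs in the prism with $-\ell\le n(x)<0<n(x+z)\le\ell$. The argument is
a version of the pinning lemma of Montanari and of Raghavendra and
Tan~\cite{pinning}.

For each site in the planes $-\ell,\dots,-1$ and each component of
$\phi$, draw a sign $\xi$ whose conditional mean is that component. The
signs are independent given the spins. Define signs $\zeta$ in the same
way for the planes $1,\dots,\ell$. Each family has $k\ell A$ members.
The mutual information between the two families, given $X_0$, is at most
$I$. If we list each family in any order, the chain rule gives
\begin{equation}
\sum_{i,j}I(\xi_i;\zeta_j|X_0,\xi_{<i},\zeta_{<j})\le I .
\end{equation}
We keep the terms with $i,j\le q$ and average over the two orderings.
This shows that there is a collection $Y$ of fewer than $2q$ signs such
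that the mean of $I(\xi;\zeta|X_0,Y)$ over the pairs outside $Y$ is at
most $I/q^2$. By Eq.~(\ref{mi}), we can choose $q=o(A)$ with
$AI/q^2\to0$. The sum of $I(\xi;\zeta|X_0,Y)$ over these pairs is then
$o(A)$.

By Pinsker's inequality, the mean squared conditional covariance of two
signs is at most twice their conditional mutual information. For a pair
outside $Y$, this covariance equals that of the corresponding components
of $\phi$. At fixed $z$ there are $O(A)$ pairs, and only $O(q)$ of them
involve $Y$. The Cauchy-Schwarz inequality now gives Eq.~(\ref{pin}).

\subsection{Variation of $\Phi$}

Take $\ell$ even. In the gluing construction, let $Y_0=Y$, and let
$Y_\ell$ be the translate of $Y$ by $\ell t/2$. For sites of the prism
with $0\le n(x)\le\ell$, define
\begin{equation}
\psi_x^+=\langle\phi_x|X_0,Y\rangle,\quad
\psi_x^-=\langle\phi_{\theta x}|X_0,Y\rangle,
\end{equation}
and $D=\psi^+-\psi^-$. We introduce the symmetric bilinear form
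\begin{equation}
\mathcal Q(\psi,\psi')=\sum_{x,y}J(y-\theta x)\,
\langle\psi_x\cdot\psi'_y\rangle,
\end{equation}
where the sum is restricted to $1\le n(x),n(y)\le\ell$.

We compare the contributions of the pairs of sites to $\Phi(\nu)$ and
$\Phi(\mu)$. Pairs in a common slab contribute equally. Next, consider
the pairs that lie in two adjacent slabs, strictly on opposite sides of
their wall. In the glued measure they contribute
$\mathcal Q(\psi^+,\psi^+)$ and $\mathcal Q(\psi^-,\psi^-)$ at alternate
walls, by conditional independence. In $\mu$ they contribute
$\mathcal Q(\psi^-,\psi^+)+o(A)$ at each wall, by Eq.~(\ref{pin}) and
the summability of $J$. All remaining pairs differ in height by more
than $\ell$, and they contribute $O(\ell^{-3})$ per site. There are two
walls for every $2\ell A$ sites. Along the subsequence that defines
$\nu$, we therefore have
\begin{equation}
\Phi(\nu)-\Phi(\mu)=\frac{\mathcal Q(D,D)}{2\ell A}
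+O(\ell^{-3})+o(1).
\end{equation}
In view of Eq.~(\ref{max}), we can let $\ell\to\infty$, with
$K=K(\ell)\to\infty$ sufficiently fast, in such a way that
\begin{equation}
\mathcal Q(D,D)/A\to0
\label{qzero}
\end{equation}
and Eq.~(\ref{pin}) still holds for every fixed $z$. From now on, limits
are taken along this sequence.

\subsection{Positivity of the two-point function}

Power-law kernels are reflection positive~\cite{FILS-78}. We need a
strict form of this property. Write
$|x|^{-6}=\frac1{24}\int_0^\infty dm\,m^4e^{-m|x|}/|x|$, and take the
Fourier transform along the mirror. This gives
\begin{align}
\mathcal Q(D,D)={}&\frac1{48\pi}\int d^2p\int_{|p|}^\infty d\omega\,
(\omega^2-p^2)^{3/2}\nonumber\\
&\times\Big\langle\Big|\sum_{j=1}^\ell
e^{-\omega j/|\alpha|}\widehat D_j(p)\Big|^2\Big\rangle,
\end{align}
where $p\perp\alpha$ and
$\widehat D_j(p)=\sum_{n(x)=j}e^{ip\cdot x}D_x$.

We restrict $p$ to one cell of the reciprocal lattice of the plane, and
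$\omega$ to a fixed interval lying above all these values of $|p|$. We
regard $\widehat D_j$ as a vector in the Hilbert space of
square-integrable random functions on that cell. By Parseval's identity,
$\|\widehat D_j\|^2$ is a fixed multiple of
$\sum_{n(x)=j}\langle|D_x|^2\rangle\le4A$. Thus the polynomials
\begin{equation}
A^{-1/2}\sum_{j=1}^\ell u^j\,\widehat D_j
\end{equation}
have uniformly bounded coefficients. By Eq.~(\ref{qzero}), they tend to
zero in mean square on a fixed interval of values
$u=e^{-\omega/|\alpha|}$ inside $(0,1)$.

Fix $j$, and take the scalar product with a unit vector in the direction
of $\widehat D_j$. We obtain analytic functions that are locally
uniformly bounded in the unit disk. Every limit point vanishes on an
interval, and hence identically. By Montel's theorem the $j$th
coefficient tends to zero, that is,
\begin{equation}
A^{-1}\sum_{n(x)=j}\langle|D_x|^2\rangle\to0 .
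\label{dzero}
\end{equation}
For $j=0$ the left-hand side vanishes identically.

Finally, fix a finite set of sites with $n\ge0$. Let an overline denote
the average over the lattice translations $v$, parallel to the mirror,
that bring this set inside the prism. There are $A-O(K)$ of them. For
any two sites $x,y$ of the set, translation invariance and
Eqs.~(\ref{pin}) and (\ref{dzero}) give
\begin{align}
G(y-\theta x)
&=\overline{\langle\psi^-_{x+v}\cdot\psi^+_{y+v}\rangle}+o(1)\nonumber\\
&=\overline{\langle\psi^+_{x+v}\cdot\psi^+_{y+v}\rangle}+o(1).
\end{align}
If one of the two sites lies on the mirror, the conditional covariance
vanishes and the first line is exact. The matrix $G(y-\theta x)$ is
therefore a limit of Gram matrices, so it is symmetric and positive
semidefinite. Since $\mu$ was chosen independently of $\theta$, this
proves Proposition 1.

\end{document}
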